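\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ex}{\mathrm{ex}}
\newcommand{\miss}{\mathrm{miss}}
\newcommand{\df}{\mathrm{def}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cR}{\mathcal R}
\newcommand{\one}{\mathbf 1}

\title{The second-order term in the number of $C_4$-free graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Yang recently showed that there are $2^{(1/2+o(1))n^{3/2}}$ $C_4$-free graphs on $n$ vertices. We prove the upper bound $2^{n^{3/2}/2+O(n\log^2n)}$, whose error term is best possible up to a factor $\log n$. It comes from a stability theorem, which also shows that almost every $C_4$-free graph has $(\frac12+o(1))\ex(n,C_4)$ edges. Along the way we prove that there are at most $2^{O(q^2\log^2q)}$ projective planes of order $q$.
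\end{abstract}

\section{Introduction}

Write $\ex(n,H)$ for the largest number of edges in an $n$-vertex graph that does not contain $H$ as a subgraph. The subgraphs of a single extremal graph give $2^{\ex(n,H)}$ labelled $H$-free graphs. How far is this from the total? When $H$ is not bipartite, Erd\H{o}s, Frankl and R\"odl~\cite{EFR} proved that the exponent is correct up to a factor $1+o(1)$. For bipartite $H$ it need not be, as Morris and Saxton~\cite{MS} showed for $C_6$.

This paper concerns $H=C_4$. Let $f(n)$ be the number of $C_4$-free graphs on $[n]=\{1,\dots,n\}$, take logarithms to base $2$, and put
\[
 m=m(n)=\tfrac12n^{3/2}+\tfrac14n .
\]
Reiman~\cite{Reiman} proved that $\ex(n,C_4)\le m$. When $q$ is a prime power and $n=q^2+q+1$, the polarity graph~\cite{Brown,ERS} gives $\ex(n,C_4)\ge m-O(n)$. Together with the bound of Baker, Harman and Pintz~\cite{BHP} on prime gaps, it gives $\ex(n,C_4)\ge m-O(n^{1.2625})$ for all $n$.

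Kleitman and Winston~\cite{KW} proved that $\log f(n)\le(1.082+o(1))n^{3/2}$. Recently Yang~\cite{Y1} settled a question of Erd\H{o}s by proving that $\log f(n)=(\frac12+o(1))n^{3/2}$, and then obtained the corresponding results for $K_{2,t}$ and $K_{3,3}$~\cite{Y2}. In these theorems the error is an unspecified $o(1)$ fraction of the main term. For $C_4$ we reduce it to nearly linear size.

\begin{theorem}\label{thm:main}
We have
\[
 \log f(n)\le\tfrac12n^{3/2}+O(n\log^2n).
\]
If $n=q^2+q+1$ with $q$ a prime power, then $\log f(n)\ge\frac12n^{3/2}+n\log n-O(n)$.
\end{theorem}

For these $n$, the difference $\log f(n)-\ex(n,C_4)$ therefore has order between $n\log n$ and $n\log^2n$. We have not been able to close this gap. For all $n$ we get $\log f(n)=\ex(n,C_4)+O(n^{1.2625})$, where the error is the uncertainty in $\ex(n,C_4)$ itself.

The upper bound rests on a stability theorem. Define the \emph{defect} of a $C_4$-free graph $G$ on $[n]$ by
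\[
 \df(G)=\min_R\bigl(m-e(R)+e(G\setminus R)\bigr),
\]
where $R$ ranges over all $C_4$-free graphs on $[n]$. Thus $0\le\df(G)\le m$, and small defect means that $G$ is almost contained in an almost extremal $C_4$-free graph.

\begin{theorem}\label{thm:stability}
There are constants $c,K>0$ such that, for all $n\ge2$ and $h\ge Kn\log^2n$, at most $2^{m-ch}$ $C_4$-free graphs on $[n]$ have defect at least $h$.
\end{theorem}

Balogh and Samotij~\cite{BS} proved that a typical $C_4$-free graph has at most $(1-\varepsilon)\ex(n,C_4)$ edges, for some fixed $\varepsilon>0$. Theorem~\ref{thm:stability} identifies the typical number.

\begin{corollary}\label{cor:typical}
Almost all $C_4$-free graphs on $[n]$ have defect $O(n^{1.2625})$ and $\frac14n^{3/2}+O(n^{1.39})$ edges. If $n=q^2+q+1$ with $q$ a prime power, then almost all have defect $O(n\log^2n)$ and $\frac14n^{3/2}+O(n^{5/4}\log^{3/2}n)$ edges.
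\end{corollary}

One step of the proof also counts projective planes. The best earlier bound we know of is $2^{O(q^2\log^3q)}$, which follows from the work of Boyadzhiyska, Das and Szab\'o~\cite{BDS} on orthogonal Latin squares.

\begin{theorem}\label{thm:planes}
There are at most $2^{O(q^2\log^2q)}$ projective planes of order $q$.
\end{theorem}

Our approach is to count the graphs of defect about $h$ separately for each $h$, with errors that are small compared with $h$ and not merely with $n^{3/2}$. The main new ingredient is that an almost extremal $C_4$-free graph can be approximately described using $O(n\log^2n)+o(h)$ bits. Inside a container we use a variant of an algorithm of Campos and Samotij~\cite{CS}. We then follow Yang~\cite{Y1}: the splitting of vertices, the weighted Cauchy--Schwarz argument and the reduction to matchings all come from that paper. We also need a stable form of its matching inequality.

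In Section~\ref{sec:prelim} we derive Theorems~\ref{thm:main} and~\ref{thm:stability} and Corollary~\ref{cor:typical} from three propositions. These are proved in Sections~\ref{sec:net}, \ref{sec:container} and~\ref{sec:inside}, and Section~\ref{sec:net} also contains the proof of Theorem~\ref{thm:planes}. Section~\ref{sec:matching} treats matchings.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Graphs have vertex set $[n]$ unless we say otherwise, and are identified with their edge sets. We use $N_G(v)$, $d_G(v)$, $\Delta(G)$ and $e(G)$ in the usual way, and $d_G(a,b)=|N_G(a)\cap N_G(b)|$. Let $\miss_G(u)$ be the number of $v\in[n]$ with $N_G(u)\cap N_G(v)=\varnothing$. A \emph{cherry} is a path with two edges. A $C_4$-free graph is \emph{tidy} if every nonzero degree lies in $[\sqrt n/4,2\sqrt n]$.

We assume that $n$ is large. Implied constants are absolute, $x\ll y$ means $x=o(y)$, and $x_+=\max\{x,0\}$. A \emph{$\rho$-random} subset contains each element independently with probability $\rho$. We often use the Chernoff bound $\Pr(X\le\mathbb EX/2)\le e^{-\mathbb EX/8}$ for a sum $X$ of independent indicators.

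\subsection{Basic estimates}

If any two of the sets $A_1,\dots,A_z$ share at most one element, then
\begin{equation}\label{eq:union}
 |A_1\cup\dots\cup A_z|\ge\sum_i|A_i|-\binom z2 .
\end{equation}

\begin{lemma}\label{lem:few}
Suppose also that each $A_i$ has at least $\sqrt n/8$ elements and that their union has at most $a\sqrt n$, where $0\le a\le\sqrt n/200$. Then $z\le16a$.
\end{lemma}

\begin{proof}
Otherwise apply~\eqref{eq:union} to $z'=\lfloor16a\rfloor+1\le\sqrt n/8$ of the sets. Their union has at least $z'\sqrt n/16>a\sqrt n$ elements.
\end{proof}

\begin{lemma}\label{lem:basic}
Let $R$ be a $C_4$-free graph.
\begin{enumerate}
\item[(a)] At most $2n$ edges of $R$ meet a vertex of degree greater than $2\sqrt n$.
\end{enumerate}
If $e(R)\ge m-h$ with $h\ge n$, then the following also hold.
\begin{enumerate}
\item[(b)] $\sum_v(d_R(v)-\sqrt n)^2+\sum_v\miss_R(v)\le5h\sqrt n$.
\item[(c)] $R$ can be made tidy by deleting at most $5h$ edges.
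\end{enumerate}
\end{lemma}

\begin{proof}
(a) By~\eqref{eq:union} applied to neighborhoods, there are fewer than $\sqrt n$ such vertices. Applying~\eqref{eq:union} again, their degrees sum to at most $2n$.

(b) Exactly $\sum_vd_R(v)(d_R(v)-1)$ ordered pairs of distinct vertices have a common neighbor. So $\sum_v\miss_R(v)\le n^2-\sum_vd_R(v)^2+2e(R)$. The left side of (b) is therefore at most
\[
 2n^2+2e(R)-4\sqrt n\,e(R)\le n/2+4h\sqrt n .
\]

(c) Delete the edges in (a). Then, while some vertex has degree in $(0,\sqrt n/4)$, delete its edges. After $j$ such steps at most $n-j$ vertices are not isolated, so
\[
 m-h-2n-j\sqrt n/4\le m(n-j)\le m-j\sqrt n/2 ,
\]
where $m(n-j)$ is the value of the function $m$ at $n-j$. Hence $j\sqrt n/4\le h+2n$.
\end{proof}

We also need the following case of~\cite[Theorem~1.2]{MS}.

\begin{theorem}[Morris and Saxton]\label{thm:MS}
For each $\delta>0$ there is $c(\delta)$ such that, for large $n$, some family of at most $2^{\delta n^{3/2}}$ graphs, each with at most $c(\delta)n^{3/2}$ edges, contains a supergraph of every $C_4$-free graph on $[n]$.
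\end{theorem}

It implies that $f(n)=2^{O(n^{3/2})}$, and that only $2^{o(n^{3/2})}$ $C_4$-free graphs have $o(n^{3/2})$ edges. Letting $\delta\to0$ slowly, it also covers all $C_4$-free graphs by $2^{o(n^{3/2})}$ graphs with at most $n^{3/2}\log\log n$ edges each.

\subsection{Outline of the proof}

The first step shows that there are few essentially different almost extremal graphs.

\begin{proposition}\label{prop:net}
For every $h\ge n$ there is a family $\cR$ of at most $2^{O(n\log^2n+h/\log n)}$ tidy graphs, each with at least $m-6h$ edges, such that every $C_4$-free graph with at least $m-h$ edges differs from some member of $\cR$ in $O(h)$ edges.
\end{proposition}

A graph of defect $O(h)$ thus lies in a member of $\cR$, apart from $O(h)$ stray edges. Listing those edges would cost $h\log n$ bits, which is too much. The second step confines them to a set of size $O(h)$ at a cost of $o(h)$ bits.

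\begin{proposition}\label{prop:container}
Let $h=h(n)$ satisfy $n\log^2n\ll h\ll n^{3/2}$, and let $\cG$ be a family of at least $2^{m-h}$ $C_4$-free graphs of defect at most $2h$. Then some graph $C$ with $e(C)\le m+O(h)$ contains at least $2^{-o(h)}|\cG|$ members of $\cG$.
\end{proposition}

The third step works inside one container. Its error depends on the number of edges beyond $m$, not on the full size of the container.

\begin{proposition}\label{prop:inside}
Let $n\log n\le h\le\Lambda$, and let $C$ be a graph with $e(C)\le m+\Lambda$. Every family $\cG$ of at least $2^{m-h}$ $C_4$-free subgraphs of $C$ has a member of defect $O(h+\Lambda/\log^{1/4}n)$.
\end{proposition}

\subsection{Deduction of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:stability}]
It is enough to prove the bound for graphs with defect in $[h,2h)$, since we can then sum over $h,2h,4h,\dots$ and adjust the constants. If no $c$ and $K$ work, there is a sequence of pairs $(n,h)$ with $h\gg n\log^2n$ for which the family $\cG$ of such graphs has size at least $2^{m-o(h)}$. As $h\le m$, we have $n\to\infty$. Passing to a subsequence, either $h\ll n^{3/2}$ or $h=\Theta(n^{3/2})$.

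Apply Proposition~\ref{prop:container} in the first case and Theorem~\ref{thm:MS} in the second. Either way we find a graph $C$ with $e(C)\le m+O(h\log\log n)$ that contains at least $2^{m-h'}$ members of $\cG$, where $n\log n\le h'\ll h$. By Proposition~\ref{prop:inside}, applied with $h'$, one of them has defect $o(h)$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $\log f(n)-m\gg n\log^2n$ along some sequence. Choose $h$ with
\[
 n\log^2n\ll h\ll\min\{n^{3/2},\ \log f(n)-m\}.
\]
By Theorem~\ref{thm:stability}, at least half of the $C_4$-free graphs have defect at most $h$. Proposition~\ref{prop:container} then gives $f(n)\le2^{e(C)+o(h)}\le2^{m+O(h)}$, a contradiction.

For the lower bound, let $P$ be the polarity graph, which is $C_4$-free and has $m-O(n)$ edges and minimum degree $q$. At least half of its subgraphs have minimum degree at least $q/4$. So there are at least $n!\,2^{e(P)-1}$ pairs $(G,\pi)$ in which $G$ has minimum degree at least $q/4$ and $\pi$ is a permutation with $\pi(G)\subseteq P$. For each such $G$, a random choice gives a set $U$ of $O(\sqrt n\log n)$ vertices containing two neighbors of every vertex. Since $P$ is $C_4$-free, $\pi$ is determined by its values on $U$. Hence $f(n)\ge n!\,2^{e(P)-1}n^{-O(\sqrt n\log n)}$.
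\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:typical}]
Let $h$ be a large constant multiple of $m-\ex(n,C_4)+n\log^2n$. As $f(n)\ge2^{\ex(n,C_4)}$, Theorem~\ref{thm:stability} shows that almost all $C_4$-free graphs have defect less than $h$. By Proposition~\ref{prop:net}, each of these is a subgraph of some $R\in\cR$ together with $O(h)$ further edges. There are $2^{O(h\log n)}$ choices for $R$ and the further edges. By Hoeffding's inequality, if $A$ is a large constant, the number of these graphs with $|e(G)-m/2|\ge A\sqrt{hm\log n}$ is at most
\[
 2^{m+O(h\log n)}e^{-A^2h\log n/2}=o\bigl(2^{\ex(n,C_4)}\bigr).
\]
It remains to insert the lower bounds on $\ex(n,C_4)$ from the introduction.
\end{proof}

\section{Approximating the almost extremal graphs}\label{sec:net}

In this section we prove Proposition~\ref{prop:net} and Theorem~\ref{thm:planes}. We view neighborhoods as lines. A sample of $O(\sqrt n\log n)$ lines makes every other line cheap to describe. A larger sample then determines all lines approximately, up to their order.

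A \emph{line system} is a sequence $(L_v)_{v\in[n]}$ of subsets of $[n]$ with the following properties: each line has at most $2\sqrt n$ points; any two lines share at most one point; and the number $d(x)$ of lines through a point $x$ is either zero or in $[\sqrt n/4,2\sqrt n]$. The neighborhoods in a tidy graph form a line system.

Let $W=\{x:d(x)>0\}$. For $B\subseteq W$ and $S\subseteq[n]$, let $\miss_S(B)$ be the number of $v\in S$ with $L_v\cap B=\varnothing$, and put $\miss(B)=\miss_{[n]}(B)$. A \emph{line of $S$} is a line $L_v$ with $v\in S$. A \emph{secant} of $B$ is a line containing at least two of its points.

Call $B\subseteq W$ \emph{admissible} if $\sum_{x\in B}d(x)\le n+2\sqrt n$. Every line is admissible, because it meets each other line at most once. An admissible set has at most $5\sqrt n$ points and satisfies
\begin{equation}\label{eq:excess}
 \sum_v(|L_v\cap B|-1)_+=\sum_{x\in B}d(x)-n+\miss(B)\le\miss(B)+2\sqrt n .
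\end{equation}

\subsection{Sets that meet almost every line}

\begin{lemma}\label{lem:blocking}
For $a\ge\log n$, at most $n^{O(a)}$ admissible sets $B$ satisfy $\miss(B)\le a\sqrt n$.
\end{lemma}

\begin{proof}
We may assume that $a\le\sqrt n/1000$, since there are only $n^{O(\sqrt n)}$ admissible sets. Given $B$, call a point \emph{special} if at least $\sqrt n/8$ lines through it miss $B$. By Lemma~\ref{lem:few} there are at most $16a$ special points. Each non-special $x\in W\setminus B$ lies on at least $\sqrt n/8$ lines that meet $B$, and these meet $B$ in disjoint sets. Taking a $(1000a/\sqrt n)$-random subset, we find $F\subseteq B$ with $|F|=O(a)$ such that every such $x$ lies on at least $62a$ lines meeting $F$. Assign one such $F$ to each $B$.

Suppose that $B$ and $B'$ receive the same set $F$. Let $Z$ consist of the points of $B'\setminus B$ that are not special for $B$. If each point of $Z$ lies on at least $k$ lines meeting $B\cap B'$, then~\eqref{eq:excess} gives
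\[
 k|Z|\le\sum_v(|L_v\cap B'|-1)_+\le2a\sqrt n .
\]
Since $F\subseteq B\cap B'$, we may take $k=62a$. Hence $|B'\setminus B|\le\sqrt n/31+16a\le\sqrt n/16$, and by symmetry $|B\setminus B'|\le\sqrt n/16$. This allows us to take $k=\sqrt n/8-\sqrt n/16$, which gives $|B'\setminus B|\le32a+16a$. By symmetry, $|B\triangle B'|\le96a$. So there are $n^{O(a)}$ choices for $F$, and each is assigned to $n^{O(a)}$ sets.
\end{proof}

\begin{lemma}\label{lem:sample}
There is a constant $K_0$ such that a $(K_0\log n/\sqrt n)$-random set $S_0\subseteq[n]$ has the following property with probability $1-o(1)$. For every $i\ge0$, at most $2^{O(i+\log^2n)}$ admissible sets $B$ satisfy $\miss_{S_0}(B)\le i$.
\end{lemma}

\begin{proof}
Let $n^{Aa}$ be the bound in Lemma~\ref{lem:blocking}, and put $K_0=16(A+1)$. Let $a\ge\log n$ be an integer, and let $B$ be admissible with $(a-1)\sqrt n<\miss(B)\le a\sqrt n$. The probability that $\miss_{S_0}(B)$ is at most half its mean is at most $n^{-(A+1)a}$. By a union bound, with probability $1-o(1)$ this happens for no such $a$ and $B$. In that case $\miss_{S_0}(B)\le i$ implies
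\[
 \miss(B)\le\sqrt n\,\max\Bigl\{\log n,\ \frac{2i}{K_0\log n}\Bigr\},
\]
and Lemma~\ref{lem:blocking} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:planes}]
Label the points and lines of a plane by $[n]$, where $n=q^2+q+1$. This gives a line system with $d(x)=q+1$ for all $x$. Choose $S_0$ as in Lemma~\ref{lem:sample}, with $|S_0|=O(\sqrt n\log n)$. There are $2^{O(n\log^2n)}$ possibilities for $S_0$ and its lines. These data determine the family of admissible sets with $\miss_{S_0}(B)=0$. That family has $2^{O(\log^2n)}$ members and contains each of the $n$ lines.
\end{proof}

\subsection{A larger sample determines the lines}

Let $R$ be tidy with $e(R)\ge m-h$, where $h\ge n$, and let $L_v=N_R(v)$. Put $\rho=n^{-1/10}$ and $s=\lceil n^{1/8}\rceil$. We call $S\subseteq[n]$ \emph{good for $R$} if the following hold.
\begin{enumerate}
\item[(S1)] $\sum_{v\in S}\miss(L_v)\le50\rho h\sqrt n$.
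\item[(S2)] Every set of $s$ points with no secant among the lines of $S$ has at most $s^2/\log n$ secants in all.
\item[(S3)] For every $Z\subseteq W$ with $|Z|\le\sqrt n/8$, at least $\rho|Z|\sqrt n/16$ lines of $S$ meet $Z$ in exactly one point.
\end{enumerate}
A $\rho$-random set is good with probability at least $0.9-o(1)$. Indeed, (S1) fails with probability at most $0.1$, by Lemma~\ref{lem:basic}(b) and Markov's inequality. Property (S2) fails with probability at most $n^s\exp(-\rho s^2/\log n)=o(1)$. For (S3), each point of $Z$ is on at least $\sqrt n/8$ lines containing no other point of $Z$. So (S3) fails with probability at most $\sum_{z\ge1}n^z\exp(-\rho z\sqrt n/64)=o(1)$.

\begin{lemma}\label{lem:rigid}
Let $R$ and $R'$ be tidy graphs with at least $m-h$ edges and with $d_R(v)=d_{R'}(v)$ for all $v$. Suppose that $S$ is good for both, and that $N_R(v)=N_{R'}(v)$ for all $v\in S$. Then some map $\phi:[n]\to[n]$ satisfies
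\[
 \sum_u|N_R(u)\triangle N_{R'}(\phi(u))|=O(h).
\]
\end{lemma}

\begin{proof}
In this proof, lines and secants are those of $R'$. Call a vertex \emph{regular} if its degree is within $\sqrt n/100$ of $\sqrt n$. By Lemma~\ref{lem:basic}(b), only $O(h/\sqrt n)$ vertices are not regular, and only $O(h\sqrt n)$ pairs of points are not collinear. Each pair lies in at most one set $N_R(u)$. So all but $O(h/\sqrt n)$ vertices $u$ are regular and have at least $99\%$ of the pairs in $N_R(u)$ collinear.

Fix such a vertex $u\notin S$ and let $B=N_R(u)$. We claim that some line contains at least $0.98|B|$ points of $B$. Call a line \emph{heavy} if it contains at least $n^{1/3}$ points of $B$, and \emph{light} otherwise. Let $F$ be a uniformly random $s$-subset of $B$. No line of $S$ is a secant of $B$, so (S2) shows that $F$ has $o(s^2)$ secants. Given that $F$ contains a certain pair on a light line, it contains a third point of that line with probability $O(sn^{1/3}/\sqrt n)=o(1)$. Comparing with the expected number of secants of $F$, we see that only an $o(1)$ fraction of the pairs in $B$ lie on light lines.

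By~\eqref{eq:union}, there are at most $3n^{1/6}$ heavy lines, and so $\sum_{L\text{ heavy}}|L\cap B|\le(1+o(1))|B|$. Therefore
\[
 (0.99-o(1))|B|^2\le\sum_{L\text{ heavy}}|L\cap B|^2\le(1+o(1))|B|\max_L|L\cap B| ,
\]
which proves the claim.

Let $\phi(u)$ be the index of this line. Then $\phi(u)\notin S$. A line has at most $2\sqrt n$ points, so by~\eqref{eq:union} it is chosen by at most two vertices $u$. After discarding another $O(h/\sqrt n)$ vertices $u$, we may thus assume that $\phi(u)$ is regular. Then $Z=B\triangle N_{R'}(\phi(u))$ has at most $\sqrt n/8$ points.

A line of $S$ meets each of $B$ and $N_{R'}(\phi(u))$ at most once. If it meets $Z$ exactly once, it must miss one of these two sets. Hence (S3) gives
\[
 \rho|Z|\sqrt n/16\le\miss_S(N_R(u))+\miss_S(N_{R'}(\phi(u))).
\]
Now $\sum_u\miss_S(N_R(u))=\sum_{v\in S}\miss_R(v)$, and likewise for $R'$. So by (S1), the sizes $|Z|$ sum to $O(h)$.

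For the remaining vertices put $\phi(u)=u$. Those in $S$ contribute nothing, and the $O(h/\sqrt n)$ others contribute at most $4\sqrt n$ each.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:net}]
By Lemma~\ref{lem:basic}(c), it suffices to approximate the tidy graphs $R$ with at least $m-6h$ edges. We use $6h$ in place of $h$ in the definition of a good set. For each $R$, independent random choices and Markov's inequality give a set $S_0$ as in Lemma~\ref{lem:sample} and a good set $S$ such that
\[
 |S_0|=O(\sqrt n\log n),\qquad
 \sum_{v\in S}i_v=O(\rho h\log n),\quad\text{where }i_v=\miss_{S_0}(N_R(v)).
\]

The \emph{code} of $R$ consists of its degrees, the sets $S_0$ and $S$, the lines of $S_0$, the numbers $i_v$, and finally the lines of $S$. All items but the last have $2^{O(n\log^2n)}$ possibilities. They determine which sets are admissible, and they determine the function $\miss_{S_0}$. So they leave $2^{O(i_v+\log^2n)}$ possibilities for the line with index $v\in S$. The number of codes is therefore $2^{O(n\log^2n+h/\log n)}$.

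For each code fix one graph $R'$ with that code. Lemma~\ref{lem:rigid} assigns one of $n^n$ maps $\phi$ to every $R$ with the same code. Two graphs with the same code and the same map differ in $O(h)$ edges. Let $\cR$ contain one graph for each code and map that occur.
\end{proof}

\section{Building a container}\label{sec:container}

We now prove Proposition~\ref{prop:container}. By Proposition~\ref{prop:net} and the pigeonhole principle, we may shrink $\cG$ by a factor $2^{o(h)}$ and assume that there is a single tidy graph $R$ with
\[
 e(R)\ge m-O(h),\qquad e(G\setminus R)=O(h)\quad\text{for all }G\in\cG .
\]
We still have $|\cG|\ge2^{m-2h}$. The plan is to delete the parts of $R$ on which $G$ does not look like a random subgraph. Each deletion shortens the description of $G\cap R$, and what is left of $R$ restricts $G\setminus R$.

\subsection{Trimming the reference graph}

Let $\ell=\lceil\sqrt n/8\rceil$. Given $G\in\cG$, start with $R'=R$ and apply the following steps for as long as possible.
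\begin{enumerate}
\item[(i)] If the ends of an edge $ux$ of $G$ are joined by at least $\ell$ paths of length three in $R'$, delete from $R'$ the edges of the first $\ell$ such paths, in a fixed order.
\item[(ii)] If a vertex $x$ has degree $d\ge\sqrt n/2$ in $R'$, and at most $d/4$ of these edges belong to $G$, delete all $d$ of them from $R'$.
\end{enumerate}
The \emph{transcript} is the sequence of pairs $ux$ and vertices $x$ used. It determines the final graph $R'$. Let $b=e(R)-e(R')$. Each step deletes at least $\sqrt n/4$ edges, so there are $2^{O(b\log n/\sqrt n)}=2^{o(b)}$ transcripts with a given value of $b$.

The paths in (i) are edge-disjoint because $R$ is $C_4$-free, and none of them lies in $G$ because $G$ is $C_4$-free. So there are at most $7^\ell$ possibilities for $G$ on these $3\ell$ edges. On the $d$ edges in (ii) there are at most $\sum_{i\le d/4}\binom di\le2^{0.82d}$. Since $\log7<0.95\cdot3$,
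\begin{equation}\label{eq:saving}
 \text{for a given transcript, $G\cap R$ takes at most $2^{m-b/20}$ values.}
\end{equation}

\subsection{Locating the stray edges}

\begin{lemma}\label{lem:stray}
Fix a transcript with $b\ll n^{3/2}$. There is a family of $2^{o(h+b)}$ graphs $J$, each with $O(h+b)$ edges, such that every $G\in\cG$ with this transcript satisfies $G\setminus R\subseteq J$ for one of them.
\end{lemma}

\begin{proof}
Put $h'=h+b$, so that $e(R')\ge m-O(h')$. Let $X$ be the set of vertices $x$ with $d_{R'}(x)<\sqrt n/2$ or $\miss_{R'}(x)>n/200$, and let $Y=[n]\setminus X$. Lemma~\ref{lem:basic}(b) gives $|X|=O(h'/\sqrt n)=o(n)$. We treat three kinds of edges.

\smallskip\noindent\emph{Edges inside $X$.} The graph $G[X]$ has $O(|X|^{3/2})=o(h')$ edges, and there are $2^{O(|X|^{3/2})}=2^{o(h')}$ possibilities for it. We put it into $J$.

\smallskip\noindent\emph{Edges inside $Y$.} Let $J_1$ consist of the pairs $ux$ inside $Y$ that are not edges of $R'$ and are joined by fewer than $\ell$ paths of length three in $R'$. Since (i) no longer applies, $J_1$ contains every edge of $G\setminus R$ inside $Y$.

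Let $ux\in J_1$. Each $v\in N_{R'}(x)$ that has a common neighbor with $u$ in $R'$ gives such a path. So at least $\sqrt n/8$ vertices of $N_{R'}(x)$ are among the $\miss_{R'}(u)$ vertices that have none. By Lemma~\ref{lem:few}, $u$ has degree at most $16\,\miss_{R'}(u)/\sqrt n$ in $J_1$. Thus $e(J_1)=O(h')$ by Lemma~\ref{lem:basic}(b), and we put $J_1$ into $J$.

\smallskip\noindent\emph{Edges between $X$ and $Y$.} Here we use the algorithm of Kleitman and Winston~\cite{KW}. Put
\[
 \omega=\sqrt{h/(n\log^2n)}\to\infty,\qquad \rho=\omega\log^2n/\sqrt n,\qquad G'=G\cap R'.
\]
Since (ii) no longer applies, each $x\in Y$ has $d_{G'}(x)>\sqrt n/8$. A $\rho$-random choice gives a set $S$ with $|S|\le2\rho n$ that contains at least $\rho\sqrt n/16$ $G'$-neighbors of every $x\in Y$. We record $S$ and the edges of $G'$ that meet it. As $G'\subseteq R$ and $\Delta(R)\le2\sqrt n$, there are at most $2^{n+4\rho n^{3/2}}=2^{o(h)}$ possibilities.

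For $u\in X$, let $\Gamma_u$ be the graph on $Y$ joining two vertices when they have a common $G'$-neighbor in $S\setminus\{u\}$. It is determined by the record, and $N_G(u)\cap Y$ is independent in it. If $U\subseteq Y$ and $|U|\ge128\sqrt n$, then
\[
 \sigma=\sum_{v\in S\setminus\{u\}}|N_{G'}(v)\cap U|\ge\frac{\rho\sqrt n\,|U|}{32}\ge2|S| .
\]
Since $G'$ is $C_4$-free, convexity gives
\[
 e(\Gamma_u[U])=\sum_{v\in S\setminus\{u\}}\binom{|N_{G'}(v)\cap U|}2\ge\frac{\sigma^2}{4|S|}=\Omega(\rho|U|^2).
\]

Start with $U=Y$. While $|U|\ge128\sqrt n$, remove from $U$ the first vertex of maximum degree in $\Gamma_u[U]$. If that vertex lies in $N_G(u)$, mark it and remove its $\Gamma_u$-neighbors as well. Each mark shrinks $U$ by a factor $1-\Omega(\rho)$, so only $O(\log n/\rho)=O(\sqrt n/(\omega\log n))$ vertices are marked.

The marked set determines the final $U$, and these two sets together contain $N_G(u)\cap Y$. We put into $J$ the $O(\sqrt n)$ edges from $u$ to them. Over all $u\in X$, this adds $O(h')$ edges and involves $2^{O(|X|\sqrt n/\omega)}=2^{o(h')}$ choices.
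\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:container}]
Choose the most common value of $b$, and then the most common transcript with this value. It is shared by at least $2^{-o(h+b)}|\cG|$ graphs. Each $G\setminus R$ is $C_4$-free and has $o(n^{3/2})$ edges, so it takes $2^{o(n^{3/2})}$ values by Theorem~\ref{thm:MS}. With~\eqref{eq:saving} we obtain
\[
 m-2h-o(h+b)\le m-b/20+o(n^{3/2}).
\]
Hence $b\ll n^{3/2}$, and Lemma~\ref{lem:stray} applies. At least $2^{-o(h+b)}|\cG|$ of the graphs therefore share both the transcript and $J$. For these, $G\setminus R$ is a set of $O(h)$ edges among the $O(h+b)$ edges of $J$. Using~\eqref{eq:saving} again,
\[
 m-2h-o(h+b)\le m-b/20+O\bigl(h\log(2+b/h)\bigr).
\]
This forces $b=O(h)$, so we may take $C=R\cup J$.
\end{proof}

\section{Stability inside a container}\label{sec:inside}

This section contains the proof of Proposition~\ref{prop:inside}. Put
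\[
 t=\lceil\sqrt{\log n}\,\rceil,\qquad h_1=h+\Lambda/\sqrt t .
\]
We must find a member of $\cG$ of defect $O(h_1)$.

From each member of $\cG$, delete the edges in Lemma~\ref{lem:basic}(a). This changes its defect by at most $2n$, and at most $2^{O(n\log n)}$ graphs give the same result. We may therefore assume that every member has maximum degree at most $2\sqrt n$, and that $|\cG|\ge2^{m-O(h)}$.

For a graph $F$, let $M(F)$ be its number of matchings, including the empty one, and let
\[
 \Psi(F)=\frac12\sum_{z\in V(F)}\sqrt{d_F(z)} .
\]
Yang~\cite{Y1} proved that $\log M(F)\le\Psi(F)$, with equality for a single edge. We need the following strengthening, which is proved in Section~\ref{sec:matching}.

\begin{proposition}\label{prop:matching}
Let $\kappa=10^{-4}$. If no component of $F$ is a single edge, then $\log M(F)\le(1-\kappa)\Psi(F)$.
\end{proposition}

\subsection{Reducing to few constraints}

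The next proof adapts the algorithm behind~\cite[Theorem~E]{CS}. For us it is essential that the cost is measured by $\Lambda$ and not by $e(C)$.

\begin{lemma}\label{lem:constraints}
There are a graph $C'\subseteq C$ containing at least $2^{m-O(h_1)}$ members of $\cG$, and a family $\cF$ of subsets of $E(C')$ of sizes $2$, $3$ and $4$, such that
\begin{enumerate}
\item[(a)] $\Delta(C')=O(\sqrt n\log^2n)$;
\item[(b)] every four-cycle of $C'$ contains a member of $\cF$;
\item[(c)] every edge lies in $O(\log^{18}n)$ members of $\cF$, and $|\cF|=O(\Lambda\log^{18}n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E=E(C)$, $k=\lceil\log^2n\rceil$ and $p=1-2^{-1/k}\ge1/(2k)$. Write $E_p$ for a $p$-random subset of $E$. The union of $k$ independent copies of $E_p$ is a uniformly random subset of $E$. So every family $\cD\subseteq2^E$ that is closed under taking subsets satisfies
\begin{equation}\label{eq:downset}
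 |\cD|\le2^{|E|}\Pr(E_p\in\cD)^k .
\end{equation}

Initially let $\cD$ consist of the $C_4$-free subgraphs of $C$ of maximum degree at most $2\sqrt n$. Suppose that some $T\in\cD$ with $|T|\le3$ satisfies
\[
 \Pr(E_p\cup T\in\cD)<\tfrac78\Pr(E_p\in\cD).
\]
If at least an $n^{-7}$ fraction of the members of $\cG\cap\cD$ contain $T$, replace $\cD$ by $\{I:I\cup T\in\cD\}$. Otherwise replace it by $\{I\in\cD:T\not\subseteq I\}$. Repeat for as long as possible. Each step strictly shrinks $\cD$ and keeps it closed under taking subsets.

A set $T$ is used in at most one step of the second kind, so there are at most $n^6$ such steps. Together they reduce $|\cG\cap\cD|$ by a factor of at most $2$. A step of the first kind retains all members of $\cD$ that contain $T$, and it multiplies $\Pr(E_p\in\cD)$ by at most $7/8$. If there are $s$ steps of the first kind, then~\eqref{eq:downset} gives
\[
 \tfrac12n^{-7s}2^{|E|-O(\Lambda)}\le\tfrac12n^{-7s}|\cG|\le|\cG\cap\cD|\le2^{|E|}(7/8)^{sk}.
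\]
Hence $s=O(\Lambda/\log^2n)$, and the final family satisfies $|\cG\cap\cD|\ge2^{m-O(h_1)}$.

Let $C'=\{e:\{e\}\in\cD\}$. Let $\cF$ consist of the minimal non-members of $\cD$ of sizes $2$, $3$ and $4$. Then $C'$ contains every member of $\cD$, and (b) holds.

Let $I$ be distributed as $E_p$ conditioned on lying in $\cD$. For every $T\subseteq E$,
\[
 \Pr(T\subseteq I)=p^{|T|}\Pr(I\cup T\in\cD)\le p^{|T|}.
\]
Since the process has stopped,
\begin{equation}\label{eq:unblocked}
 \Pr(I\cup T\in\cD)\ge\tfrac78\qquad\text{whenever $T\in\cD$ and $|T|\le3$.}
\end{equation}
In particular, $\frac78p\,d_{C'}(v)\le\mathbb E\,d_I(v)\le2\sqrt n$ for every $v$, which is (a).

Suppose that $\cF$ contains sets $T\cup P_1,\dots,T\cup P_j$, where $T\ne\varnothing$, the sets $T,P_1,\dots,P_j$ are pairwise disjoint, all the $P_r$ have the same size $i\ge1$, and $j=\lfloor p^{-i}\rfloor$. By minimality, $T$ and all the $P_r$ belong to $\cD$, and they have size at most $3$. Put $x=jp^i\in[\frac12,1]$. By inclusion--exclusion,
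\[
 \Pr(I\cup T\notin\cD)\ge\Pr(P_r\subseteq I\text{ for some }r)\ge\tfrac78x-\tfrac12x^2\ge\tfrac3{16},
\]
contrary to~\eqref{eq:unblocked}.

The sunflower lemma~\cite{ER} states that among more than $i!(j-1)^i$ sets of size $i$, there are $j$ whose pairwise intersections all coincide. Apply it with $j=\lceil p^{-3}\rceil$ and $i\le3$ to the sets $A\setminus\{e\}$, where $e\in A\in\cF$ and $|A|=i+1$. By the previous paragraph, each edge $e$ lies in $O(p^{-9})=O(\log^{18}n)$ members of $\cF$.

Finally, if $\cF$ has $j$ pairwise disjoint members, then $|\cD|\le2^{|E|}(15/16)^j$, so $j=O(\Lambda)$. Every member of $\cF$ meets a maximal disjoint subfamily, and (c) follows.
\end{proof}

As in~\cite{Y1}, we single out the pairs of large codegree. Let $D$ be the graph of pairs $ab$ with $d_{C'}(a,b)\ge\sqrt n/\log^{20}n$. Let $D^t$ join distinct vertices at distance at most $t$ in $D$. Call a four-cycle $axby$ of $C'$ \emph{light} if neither of its diagonals $ab$ and $xy$ lies in $D$.

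\begin{lemma}\label{lem:diagonals}
The number of light four-cycles is $O(\Lambda\sqrt n/\log^2n)$. Moreover,
\[
 \sum_{ab\in D}d_{C'}(a,b)=O(\Lambda\log^{18}n),\qquad e(D^t)\le\Lambda n^{-1/2+o(1)} .
\]
\end{lemma}

\begin{proof}
Two disjoint edges lie in at most two four-cycles. Two adjacent edges lie in fewer than $\sqrt n/\log^{20}n$ light ones. So the first claim follows from Lemma~\ref{lem:constraints}(b) and~(c).

Let $ab\in D$, and consider the cherries of $C'$ with ends $a$ and $b$ that are not in $\cF$. Any two of them form a four-cycle, so some member of $\cF$ inside that cycle meets both. If one cherry is fixed, this member determines the other. Thus there are only $O(\log^{18}n)$ such cherries, and at least half of all the cherries with ends $a$ and $b$ belong to $\cF$.

This gives $\sum_{ab\in D}d_{C'}(a,b)\le2|\cF|$, and hence $e(D)\le\Lambda n^{-1/2+o(1)}$. Only $O(\sqrt n\log^{20}n)$ members of $\cF$ contain an edge at a given vertex, so it also gives $\Delta(D)=O(\log^{40}n)$. Each of the at most $2e(D)$ non-isolated vertices of $D$ therefore has degree $(\log n)^{O(t)}=n^{o(1)}$ in $D^t$.
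\end{proof}

\subsection{Splitting the vertices}

The construction and the lemma in this subsection follow~\cite[Section~4]{Y1}. For each vertex $u$, remove from $N_{C'}(u)$, one after another and for as long as possible, sets of $t$ vertices that are connected in $D$. These are the \emph{large parts} at $u$. The components of $D$ on the remaining vertices of $N_{C'}(u)$ are the \emph{small parts} at $u$, and each has fewer than $t$ vertices. Every part is a clique of $D^t$, and no edge of $D$ joins two different small parts at $u$.

Form a graph $H$ by replacing each $u$ with one copy for each part $P$ at $u$. This copy inherits the edges from $u$ to $P$, so it has degree $|P|$. We identify the edges of $H$ with those of $C'$.

\begin{lemma}\label{lem:CS}
Let $\Sigma$ be the sum of $\sqrt{|P|}$ over the small parts at all vertices. Then $\Sigma\le n^{3/2}+O(h_1)$.
\end{lemma}

\begin{proof}
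Define $g_u=\sum_P\one_P/\sqrt{|P|}\in[0,1]^n$, where $P$ runs over the small parts at $u$. Then $\langle\one,\sum_ug_u\rangle=\Sigma$ and $\sum_u\|g_u\|^2\le\Sigma$. If $ab\in D$, we use the bound $\langle g_a,g_b\rangle\le d_{C'}(a,b)$.

Let $a\ne b$ with $ab\notin D$. Suppose that a point $x$ lies in a small part $P$ at $a$ and a small part $Q$ at $b$. The points of $P\cap Q$ contribute $|P\cap Q|/\sqrt{|P||Q|}\le1$ to $\langle g_a,g_b\rangle$. Any other point $y$ in both supports is separated from $x$ by the small parts at $a$ or at $b$. So $xy\notin D$, and the cycle $axby$ is light. Hence $\langle g_a,g_b\rangle$ is at most $1$ plus the number of light cycles with diagonal $ab$. This bound is trivial if no such $x$ exists.

By the Cauchy--Schwarz inequality and Lemma~\ref{lem:diagonals},
\[
 \Sigma^2\le n\Bigl\|\sum_ug_u\Bigr\|^2\le n\bigl(\Sigma+n^2+O(\Lambda\sqrt n/\log^2n)\bigr).
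\]
It follows that $\Sigma\le n+n^{3/2}+O(\Lambda/\log^2n)$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:inside}}

Let $\cG'$ consist of the members of $\cG$ that lie in $C'$. For $G\in\cG'$, let $G_1$ be the union of the cherries of $G$ whose ends are adjacent in $D^t$. Since $G$ is $C_4$-free, $e(G_1)\le2e(D^t)$. By Lemma~\ref{lem:diagonals} there are $2^{O(h_1)}$ possibilities for $G_1$. So $G\setminus G_1$ takes at least $2^{m-O(h_1)}$ values. Each of them is a matching in $H$, because the parts are cliques of $D^t$.

Let $R_0\subseteq C'$ consist of the edges that are components of $H$, and let $H'$ be the rest of $H$. Then $\Psi(H)=e(R_0)+\Psi(H')$. Take a maximal family of edge-disjoint four-cycles in $R_0$, and let $j$ be its size. None of these cycles lies in $G$. By Proposition~\ref{prop:matching}, the number of values of $G\setminus G_1$ is at most
\[
 2^{e(R_0)}(15/16)^j\,2^{(1-\kappa)\Psi(H')}.
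\]
Consequently,
\begin{equation}\label{eq:slack}
 m-O(h_1)\le\Psi(H)-j/11-\kappa\Psi(H').
\end{equation}

In particular,
\[
 \frac12\sum_u\sum_{P\text{ part at }u}\bigl(|P|-\sqrt{|P|}\bigr)=e(C')-\Psi(H)=O(\Lambda).
\]
So there are $O(\Lambda/t)$ large parts, and they contribute $O(\Lambda/\sqrt t)$ to $\Psi(H)$. Together with Lemma~\ref{lem:CS}, this gives $\Psi(H)\le m+O(h_1)$. Returning to~\eqref{eq:slack}, we conclude that
\[
 j=O(h_1),\qquad\Psi(H')=O(h_1),\qquad e(R_0)\ge m-O(h_1).
\]

Let $R$ be obtained from $R_0$ by deleting the edges of the $j$ cycles. It is $C_4$-free and has at least $m-O(h_1)$ edges. A matching in $H'$ has at most $\Psi(H')$ edges, so every $G\in\cG'$ satisfies
\[
 e(G\setminus R)\le e(G_1)+4j+\Psi(H')=O(h_1).
\]
Hence every member of $\cG'$ has defect $O(h_1)$.\qed

\section{A stable bound for matchings}\label{sec:matching}

It remains to prove Proposition~\ref{prop:matching}. We use the same recurrences as Yang~\cite[Section~5]{Y1}, with a modified potential. Put $\tau=0.999\le1-6\kappa$. Direct calculation gives
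\begin{equation}\label{eq:numbers}
 2^{-0.32\tau}+2^{-2.34\tau}<0.9992,\qquad 2^{-0.366\tau}+2^{-2.19\tau}<0.996 .
\end{equation}

\subsection{A numerical lemma}

Write $\eta_d=\sqrt d-\sqrt{d-1}$, which decreases with $d$. For integers $d\ge s\ge1$, set
\[
 \alpha=\tfrac12(\eta_d+\eta_s),\qquad
 \beta=\tfrac12\bigl(\sqrt d+\sqrt s+(d-1)\eta_s+(s-1)\eta_d\bigr).
\]

\begin{lemma}\label{lem:scalar}
If $d\ge3$ and $(d,s)\ne(3,2)$, then $2^{-\tau\alpha}+2^{-\tau\beta}\le1$.
\end{lemma}

\begin{proof}
If $s=1$, then $\alpha\ge\frac12$ and $\beta=(d+\sqrt d)/2>2.36$. If $(d,s)$ is $(4,2)$ or $(5,2)$, then $\alpha>0.325$ and $\beta>2.46$. These cases follow from~\eqref{eq:numbers}.

In all other cases $\alpha\le0.32$. Put $x=\eta_d$ and $y=\eta_s$. Then $2\sqrt d=1/x+x$ and $2\sqrt{d-1}=1/x-x$, and similarly for $s$. Substituting,
\[
 \beta=\frac14\Bigl(\frac1x+\frac1y\Bigr)+\frac18\Bigl(\frac y{x^2}+\frac x{y^2}\Bigr)+\frac{xy(x+y)}8
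 \ge\frac38\Bigl(\frac1x+\frac1y\Bigr)\ge\frac3{4\alpha}.
\]
So it suffices to show that
\[
 \frac{1-2^{-\tau\alpha}}{\alpha}\cdot\alpha\,2^{3\tau/(4\alpha)}\ge1 .
\]
The first factor decreases with $\alpha$, by concavity. The second decreases for $\alpha<\frac34\tau\ln2$, a range that includes $(0,0.32]$. At $\alpha=0.32$ the inequality follows from~\eqref{eq:numbers}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:matching}}

Let $\iota(F)$ be the number of components of $F$ that are single edges. We show by induction on $e(F)$ that every graph $F$ satisfies
\[
 \log M(F)\le\Phi(F):=(1-\kappa)\Psi(F)+\kappa\,\iota(F).
\]
Both sides are additive over components, and they agree on a single vertex and on a single edge. So let $F$ be connected with at least two edges.

Suppose first that $F$ is the path $P_k$ or the cycle $C_k$ on $k\ge3$ vertices. We have $M(P_3)=3$, $M(P_4)=5$, $M(C_3)=4$ and $M(C_4)=7$, and both sequences satisfy the Fibonacci recurrence. The number $\xi=7^{1/4}$ satisfies $\xi^2>\xi+1$. Hence $M(P_k)\le1.9\,\xi^{k-2}$ and $M(C_k)\le\xi^k$. On the other hand, $\Psi(P_k)=1+(k-2)/\sqrt2$ and $\Psi(C_k)=k/\sqrt2$. As $\log1.9<0.993$ and $\log\xi<0.993/\sqrt2$, we get $\log M(F)\le0.993\,\Psi(F)$.

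Now suppose that $d=\Delta(F)\ge3$, and let $F'\subseteq F$. Each single-edge component of $F'$ has an end whose degree has dropped from at least $2$ to $1$. That end accounts for a decrease in $\Psi$ of at least $\eta_2/2>1/5$. Thus $\iota(F')\le5(\Psi(F)-\Psi(F'))$, and so
\[
 \Phi(F)-\Phi(F')\ge\tau\bigl(\Psi(F)-\Psi(F')\bigr).
\]
By induction, it is therefore enough to write $M(F)=\sum_iM(F_i)$ for subgraphs $F_i$ with fewer edges, where $\Psi(F)-\Psi(F_i)\ge\alpha_i$ and $\sum_i2^{-\tau\alpha_i}\le1$.

Choose $u$ of degree $d$, and among its neighbors choose $v$ of the largest degree $s$. Then
\[
 M(F)=M(F-uv)+M(F-u-v).
\]
Deleting $uv$ lowers $\Psi$ by $\alpha$. When $u$ and $v$ are deleted, their own contribution $(\sqrt d+\sqrt s)/2$ is lost. In addition, each of the other $d-1$ edges at $u$ lowers the contribution of its far end by at least $\eta_s/2$. Each of the other $s-1$ edges at $v$ does so by at least $\eta_d/2$. The total decrease is at least $\beta$, and Lemma~\ref{lem:scalar} completes the step unless $(d,s)=(3,2)$.

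In that case, let $w$ be the second neighbor of $v$.

\smallskip\noindent\emph{Case 1: $d_F(w)\le2$.} The three other edges at $u$ and $v$ end at vertices of degree at most $2$. So deleting $u$ and $v$ lowers $\Psi$ by at least $(\sqrt3+\sqrt2+3\eta_2)/2>2.19$. Since $\alpha=(\sqrt3-1)/2>0.366$, the second inequality in~\eqref{eq:numbers} applies.

\smallskip\noindent\emph{Case 2: $d_F(w)=3$.} Here we use
\[
 M(F)=M(F-v)+M(F-v-u)+M(F-v-w).
\]
In a graph of maximum degree at most $3$, deleting a vertex of degree $2$ lowers $\Psi$ by at least $\sqrt2/2+\eta_3>1.02$. This applies to $v$ in $F$, and to each of $u$ and $w$ in $F-v$. The three decreases thus exceed $1.02$, $2.04$ and $2.04$. As $1.02\tau>1$, the required sum is less than $\frac12+\frac14+\frac14=1$.\qed

\end{document}
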